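\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\inter}{\mathcal{I}}
\newcommand{\link}{\mathcal{L}}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}

\begin{document}

\title{Short proofs of Parsa's theorems on simplicial $d$-complexes embeddable in the euclidean $2d$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Parsa proved that a simplicial $d$-complex on $n$ vertices that embeds continuously in $\R^{2d}$ has $O(n^{d+1-1/3^{d-1}})$ simplices of dimension $d$. We give a short self-contained proof. It consists of a system of linear equations, van Kampen's parity count, and one identity in characteristic two. It yields the stronger inequality $f_d\le (d+2)f_{d-1}$, and so the optimal order $O(n^d)$. We also give a direct proof of Parsa's theorem that triple intersections of link-complexes are linklessly embedded.
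\end{abstract}

\section{Introduction and Overview of Results}

A planar graph has at most three times as many edges as vertices. One would like a similar statement for a $d$-complex $K$ that embeds in $\R^{2d}$, where $d\ge1$. Write $f_i(K)$ for the number of $i$-simplices of $K$, and $f_d(n)$ for the largest value of $f_d(K)$ when $K$ has $n$ vertices and embeds continuously in $\R^{2d}$.

Parsa \cite{Par} approached this question through the link-complexes of vertices. His first result is the following restriction on them; the notation is recalled in Section~\ref{s:basic}.

\begin{Theorem}[{\cite[Theorem 1]{Par}}]\label{t:links}
Let $\iota:|K|\to\R^{2d}$ be a PL embedding of a $d$-complex, and let $L$ be the intersection of the link-complexes of three distinct vertices. For every vertex $v$ with $L\subset L(v)$, the map $\iota_v$ embeds $L$ linklessly in the sphere $S(v)$.
\end{Theorem}

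His main quantitative result \cite[Theorem 3]{Par} is the bound
\begin{equation}\label{e:parsa}
f_d(n)=O\big(n^{d+1-1/3^{d-1}}\big),
\end{equation}
which improved the exponent $d+1-1/3^d$ of Dey \cite{Dey}. Our chief purpose is a simpler proof of \eqref{e:parsa}. The argument proves more.

\begin{Theorem}\label{t:main}
If a $d$-complex $K$ on $n$ vertices embeds continuously in $\R^{2d}$, then
\[
f_d(K)\le (d+2)\,f_{d-1}(K)\le (d+2)\binom nd .
\]
In particular $f_d(n)=O(n^d)$, and \eqref{e:parsa} holds for every $d\ge1$.
\end{Theorem}

The shortest earlier proof of \eqref{e:parsa} that we know is A.~Skopenkov's exposition \cite{ASk} of Parsa's argument. It quotes two theorems: the non-embeddability of a join of three-point sets, and the linear bound for graphs with no subdivision of a fixed complete graph. It then inducts on $d$, using an inequality of K\H{o}v\'ari--S\'os--Tur\'an type. We need neither quoted theorem, nor the inequality, nor the induction. If $K$ has too many $d$-simplices, a linear system has more unknowns than equations. We count the crossings of $K$ with weights made from a nonzero solution. The count is zero if $K$ embeds, but it equals a polynomial whose terms cannot cancel. The only topology is van Kampen's parity count, whose proof we include.

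The first inequality of Theorem~\ref{t:main} is known as the Gr\"unbaum--Kalai--Sarkaria conjecture \cite{Gru,Kal}. Adiprasito \cite{Adi} deduced it for PL embeddings from his hard Lefschetz theorem for spheres, and left the case of continuous embeddings open there. See \cite{HNS} for a recent account, including the special difficulties of $d=2$. Our proof uses no face rings or Lefschetz theorems, and it treats continuous embeddings in all dimensions at once.

\paragraph{Remark on sources}
The plan of attacking the conjecture through the van Kampen obstruction is due to Sarkaria and Kalai and was pursued by Nevo and Wagner; see \cite{Kal,Nev,Wag}. Our linear equations are a form of the equations for stresses \cite{Lee}. From Papadakis and Petrotou \cite{PP} we borrow the idea of taking indeterminates over a field of characteristic two, so that a quadratic form has no nontrivial zero. Their method was simplified in \cite{KX,Katz}, and carried out on the moment curve in \cite{AHKKS}. What we believe to be new is the direct passage from a stress to the weights \eqref{e:z}, and the evaluation of their crossing count in Lemma~\ref{l:comb}.

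For Theorem~\ref{t:links} the gain is more modest, since the proof in \cite{ASk} is already short. We keep the idea of coning two cycles from different vertices, which appears in \cite{MSk,Par,ASk}. One small translation then replaces the passage to the complement of a ball and the lemma on disjoint disks in a ball.

\paragraph{organization of the paper}
Section~\ref{s:basic} fixes notation and proves the parity count. Theorem~\ref{t:links} is proved in Section~\ref{s:links}. Theorem~\ref{t:main} is proved in Section~\ref{s:bound}, which is independent of Section~\ref{s:links}. The identity that it needs is in Section~\ref{s:comb}.

\section{Basic Concepts}\label{s:basic}

Complexes are finite, with vertices $1,\dots,n$. A simplex $\sigma$ is a set of vertices, and $|\sigma|\subset|K|$ is its realization. The letters $\sigma,\tau$ always denote $d$-simplices of $K$.

\paragraph{link-complexes}
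The \emph{link-complex} $L(v)$ consists of the simplices $\alpha\not\ni v$ with $\alpha\cup\{v\}\in K$. For a chain $a$ in $L(v)$, we write $va$ for its cone with apex $v$. If $\iota$ is a PL embedding, then inside a small sphere $S(v)$ centered at $\iota(v)$ the image of $K$ is a straight cone. Its base is the image of an embedding $\iota_v:|L(v)|\to S(v)$.

\paragraph{intersection and linking numbers}
We write $\inter$ for the integer intersection number of chains. Two cycles of complementary positive dimensions in a euclidean space have intersection number zero \cite{ST}. Disjoint $(d-1)$-cycles $a,b$ in a $(2d-1)$-sphere have \emph{linking number} $\link(a,b)=\inter(a,D)$, where $D$ is any chain with boundary $b$. (For $d=1$, cycles are reduced.) An embedding of a $(d-1)$-complex is \emph{linkless} if the images of any two disjoint simplicial $(d-1)$-cycles have linking number zero.

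\paragraph{van Kampen's parity count}
For $\sigma=\{v_0<\dots<v_d\}$ and $\tau=\{w_0<\dots<w_d\}$, write $\sigma\prec\tau$ if
\[
v_0<w_0<v_1<w_1<\dots<v_d<w_d .
\]
We say that the two simplices \emph{alternate} if $\sigma\prec\tau$ or $\tau\prec\sigma$. The next lemma and its proof are classical \cite{vK}.

\begin{Lemma}\label{l:vk}
Let $K$ embed continuously in $\R^{2d}$. Let $z(\sigma,\tau)$ be a symmetric function with values in a ring of characteristic two, which vanishes unless $\sigma$ and $\tau$ are disjoint. Suppose that $\sum_{\sigma\supset\rho}z(\sigma,\tau)=0$ for every $(d-1)$-simplex $\rho$ and every $\tau$. Then $\sum_{\sigma\prec\tau}z(\sigma,\tau)=0$.
\end{Lemma}

\begin{proof}
Let $g$ be the simplex-wise linear map that sends the vertex $v$ to $(v,v^2,\dots,v^{2d})$. Any $2d+2$ of these points have a unique affine dependence up to scaling, and its coefficients alternate in sign. So the images of disjoint $d$-simplices cross once if the simplices alternate, and do not meet otherwise.

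Approximate a homotopy from the embedding to $g$ by a PL homotopy $F_s$ in general position, with $F_1=g$. By compactness, $F_0$ still sends disjoint simplices to disjoint sets. For disjoint simplices $\alpha,\beta$ put
\[
X(\alpha,\beta)=\{(x,y,s)\in|\alpha|\times|\beta|\times[0,1] : F_s(x)=F_s(y)\}.
\]
By general position, $X(\rho,\tau)$ is a finite set when $\dim\rho=d-1$; let $e(\rho,\tau)$ be its size. Likewise $X(\sigma,\tau)$ consists of circles and arcs, and the ends of the arcs are its points on the boundary of $|\sigma|\times|\tau|\times[0,1]$. No end has $s=0$, and the number of ends is even. Hence the number of crossings of $\sigma$ and $\tau$ under $g$ is congruent modulo $2$ to
\[
\sum_{\rho\subset\sigma}e(\rho,\tau)+\sum_{\rho\subset\tau}e(\rho,\sigma),
\]
where $\rho$ runs over $(d-1)$-faces. Multiply by $z(\sigma,\tau)$ and sum over unordered disjoint pairs $\{\sigma,\tau\}$. This gives
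\[
\sum_{\sigma\prec\tau}z(\sigma,\tau)
=\sum_{\rho\cap\tau=\emptyset}e(\rho,\tau)\sum_{\sigma\supset\rho}z(\sigma,\tau)=0 .\qedhere
\]
\end{proof}

\section{Links in Link-complexes}\label{s:links}

\begin{proof}[Proof of Theorem~\ref{t:links}]
Two of the three given vertices, say $u$ and $w$, differ from $v$. Let $a,b$ be disjoint $(d-1)$-cycles of $L$, let $a',b'$ be their images under $\iota_v$, and take $\iota(v)$ as the origin. The $d$-cycles
\[
A=\iota(va-ua),\qquad B=\iota(vb-wb)
\]
meet only at the origin. Near it they coincide with the infinite cones $\hat A,\hat B$ over $a',b'$.

Choose a generic point $p\in S(v)$ and let $\epsilon>0$. Radial projection to $S(v)$ carries the translate $\hat B+\epsilon p$ onto the spherical cone $D$ over $b'$ with apex $p$, less its base $b'$. Also, $\hat A$ is made of the rays through $a'$. So the points of $\hat A\cap(\hat B+\epsilon p)$ correspond to those of $a'\cap D$, with the same signs up to an overall convention. As $\epsilon\to0$ these finitely many points tend to the origin. By compactness, so do all points of $A\cap(B+\epsilon p)$. For small $\epsilon$ we therefore have
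\[
\link(a',b')=\pm\inter(a',D)=\pm\inter(\hat A,\hat B+\epsilon p)=\pm\inter(A,B+\epsilon p)=0.\qedhere
\]
\end{proof}

\section{Bounding the Number of $d$-Simplices}\label{s:bound}

We assign an indeterminate $t_v$ to each vertex and compute in the polynomial ring $\Lambda=\F_2[t_1,\dots,t_n]$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that $f_d(K)>(d+2)f_{d-1}(K)$. Take an unknown $c_\sigma$ for each $d$-simplex, and set $c_\alpha=0$ for all other sets $\alpha$ of vertices. For each $(d-1)$-simplex $\rho$ impose the $d+2$ equations
\begin{equation}\label{e:system}
\sum_v c_{\rho\cup\{v\}}\,t_v^{\,j}=0,\qquad j=0,1,\dots,d+1 .
\end{equation}
There are more unknowns than equations, so there is a nonzero solution over the field of fractions of $\Lambda$. Clearing denominators, we may take all $c_\sigma$ in $\Lambda$. Define
\begin{equation}\label{e:z}
z(\sigma,\tau)=c_\sigma c_\tau\prod_{v\in\sigma,\ w\in\tau}(t_v+t_w).
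\end{equation}

This function is symmetric. It vanishes when $\sigma$ and $\tau$ share a vertex $v$, because $t_v+t_v=0$. For fixed $\rho$ and $\tau$, the value $z(\rho\cup\{v\},\tau)$ is $c_{\rho\cup\{v\}}$ times a fixed polynomial of degree at most $d+1$ evaluated at $t_v$. So \eqref{e:system} gives $\sum_{\sigma\supset\rho}z(\sigma,\tau)=0$. By Lemma~\ref{l:vk}, the left side of the following identity is zero; the identity itself is Lemma~\ref{l:comb} below.
\begin{equation}\label{e:identity}
\sum_{\sigma\prec\tau}z(\sigma,\tau)
=\sum_\sigma\Big(c_\sigma\prod_{\substack{v,w\in\sigma\\ v<w}}(t_v+t_w)\Big)^{2}\prod_{v\in\sigma}t_v .
\end{equation}
In a square in $\Lambda$ all exponents are even. Thus in each monomial of the summand indexed by $\sigma$, the variables with odd exponent are exactly the $t_v$ with $v\in\sigma$. Different summands therefore have no monomial in common. Since some $c_\sigma$ is nonzero, so is the right side of \eqref{e:identity}, a contradiction.
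\end{proof}

\subsection{A Combinatorial Lemma}\label{s:comb}

The case $d=0$ shows the idea. If $\sum_v c_v=0$, then
\[
\sum_{v<w}c_vc_w(t_v+t_w)=\sum_{v,w}c_vc_w\,(t_{\min(v,w)}+t_w)
=\sum_{v,w}c_vc_w\,t_{\min(v,w)}=\sum_v c_v^2\,t_v ,
\]
where in the last step the terms $(v,w)$ and $(w,v)$ cancel. The general proof makes the same three steps along a matching between $\sigma$ and $\tau$.

\begin{Lemma}\label{l:comb}
If $c$ satisfies \eqref{e:system} and $z$ is given by \eqref{e:z}, then \eqref{e:identity} holds.
\end{Lemma}

\begin{proof}
A \emph{matching} $M\subset\sigma\times\tau$ is the graph of a bijection from $\sigma$ to $\tau$. For a function $h$ on ordered pairs of vertices, put
\[
T(h)=\sum_{\sigma,\tau,M}c_\sigma c_\tau
\prod_{(v,w)\in M}h(v,w)\prod_{(v,w)\in(\sigma\times\tau)\setminus M}(t_v+t_w).
\]
The sum is over all ordered pairs $(\sigma,\tau)$, disjoint or not, and all their matchings. We use the two functions
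\[
h_0(v,w)=t_{\min(v,w)},\qquad
h_1(v,w)=h_0(v,w)+t_w=\begin{cases}t_v+t_w&\text{if }v<w,\\ 0&\text{otherwise.}\end{cases}
\]

\emph{Step 1: $T(h_1)$ is the left side of \eqref{e:identity}.}
The pair $(\sigma,\tau)$ contributes $z(\sigma,\tau)$ once for each matching all of whose pairs have $v<w$. Modulo $2$, the number of such matchings is the determinant of the $0/1$ matrix whose columns are the indicator vectors of the sets $\{v\in\sigma:v<w\}$, for $w\in\tau$. These $d+1$ sets are nested. So the determinant is $1$ if their sizes are $1,2,\dots,d+1$; otherwise a column is zero or repeated. Only disjoint pairs contribute, and for them the condition on sizes says that $\sigma\prec\tau$.

\emph{Step 2: $T(h_1)=T(h_0)$.}
Fix $\tau=\{w_0,\dots,w_d\}$. Choosing $\sigma$ and $M$ amounts to choosing the partner $v_i$ of each $w_i$. So $\tau$ contributes
\[
c_\tau\sum_{v_0,\dots,v_d}c_{\{v_0,\dots,v_d\}}\prod_{i=0}^d h(v_i,w_i)\,P_i(t_{v_i}),
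\qquad\text{where } P_i(x)=\prod_{j\ne i}(x+t_{w_j}).
\]
Here each $v_i$ may run over all vertices, since $c$ vanishes off the $d$-simplices. Replace $h_1$ by $h_0$ in one factor at a time. The $i$-th replacement changes that factor by $t_{w_i}P_i(t_{v_i})$, a polynomial of degree $d$ in $t_{v_i}$, and no other factor of the product depends on $v_i$. Summing over $v_i$ first, we see from \eqref{e:system} that the total does not change.

\emph{Step 3: $T(h_0)$ is the right side of \eqref{e:identity}.}
Since $h_0$ is symmetric, the triples $(\sigma,\tau,M)$ and $(\tau,\sigma,M^{-1})$ give equal terms. So the terms with $\sigma\ne\tau$ cancel in pairs. If $\sigma=\tau$ and $M$ omits some pair $(v,v)$, the term has the factor $t_v+t_v=0$. Only the identity matching remains, and it gives the summand indexed by $\sigma$ in \eqref{e:identity}.
\end{proof}

\section{Discussion}

The proof of Theorem~\ref{t:main} shows that, for an embeddable complex, the system \eqref{e:system} has no nonzero solution. This also gives the exact value
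\[
f_d(n)=\binom n{d+1}-\binom{n-d-2}{d+1}\qquad(n\ge 2d+2).
\]
To see it, work over the field of fractions of $\Lambda$. Let $W$ be the space of vectors $(x_v)$ with $\sum_v x_vt_v^{\,j}=0$ for $0\le j\le d+1$; its dimension is $n-d-2$. Given $d+1$ vectors of $W$, the maximal minors of the matrix they form solve \eqref{e:system} on the complete $d$-complex, by expansion along the column $v$. These solutions span the exterior power $\bigwedge^{d+1}W$, of dimension $\binom{n-d-2}{d+1}$. If $K$ omits fewer than that many $(d+1)$-sets, some nonzero solution vanishes on all the omitted sets, and $K$ does not embed. Conversely, the $d$-skeleton of the cyclic $(2d+1)$-polytope embeds in $\R^{2d}$. By Gale's evenness condition, it omits exactly the $(d+1)$-subsets of $\{2,\dots,n-1\}$ with no two consecutive elements, and there are $\binom{n-d-2}{d+1}$ of these.

Lemma~\ref{l:vk} uses only that disjoint simplices have disjoint images, so Theorem~\ref{t:main} holds for almost embeddings too. We have not treated Parsa's companion bound for $d$-complexes linklessly embeddable in $\R^{2d+1}$. Linklessness concerns pairs of disjoint cycles, and the weights \eqref{e:z} are not given as a sum of products of such pairs. It would be interesting to know whether the method extends to that setting.

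\end{document}
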